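# Limit laws for the optimal assignment between two random samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal transport between two independent samples is a random linear program whose size grows with the data. For smooth nondegenerate transport problems on bounded domains of $\mathbb R^d$, we find the limit law of its optimal solution in every dimension, with no smoothing or regularization. For $d\le3$ the solution obeys a central limit theorem centred at the true plan, and the ordinary bootstrap gives asymptotically exact confidence sets. For $d=4$ the limit is a Gaussian with an explicit nonzero mean. For $d\ge5$ the rate is $n^{-2/d}$ and the limit is deterministic. For $d=2,3$ we also find the second-order law of the optimal value. This gives the null distribution of the two-sample Wasserstein statistic for general smooth densities.

## 1. Introduction

Let $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_m\sim\nu$ be independent. Given probability vectors $\alpha,\beta$, consider
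$$\mathrm{OT}=\min\Big\{\sum_{i,j}P_{ij}\,c(X_i,Y_j):\ P\ge0,\ \sum_jP_{ij}=\alpha_i,\ \sum_iP_{ij}=\beta_j\Big\}.\tag{1}$$
Write $\hat\mu=\sum\alpha_i\delta_{X_i}$, $\hat\nu=\sum\beta_j\delta_{Y_j}$ and $\hat\pi=\sum P_{ij}\delta_{(X_i,Y_j)}$, where $P$ is any measurable choice of optimal solution. The weights are uniform unless stated otherwise. Put
$$\varepsilon_N=N^{-1}\ \ (d=1),\qquad \varepsilon_N=N^{-1}\log(2N)\ \ (d=2),\qquad \varepsilon_N=N^{-2/d}\ \ (d\ge3).$$

### 1.1 Previous results

**Programs of fixed size.** Klatt, Munk and Zemel [1] obtained limit laws for solutions of random linear programs. Liu, Bunea and Niles-Weed [2] gave tractable limits and confidence sets. For transport, these results require $\mu$ and $\nu$ to have finite support.

**The plan, for continuous marginals.** Central limit theorems are known after entropic regularization [3] or kernel smoothing [4]. Without these, they are known for quadratic cost in the one-sample problem, where one marginal is given, when $d=2,3$. See Goldman and Huesmann [5] for the displacement on the torus, González-Sanz, Mordant and Sheng [6] for potentials, and Kono [7] for functionals of the map and their bootstrap.

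For (1) itself, the stability bounds of Manole et al. [8] give $\hat\pi(f)-\pi(f)=O_P(\sqrt{\varepsilon_n})$, where $\pi$ is the population plan. For $d=3$ this is $n^{-1/3}$. To my knowledge, neither the correct rate nor a limit law for $\hat\pi$ was known for any $d\ge2$.

**The value.** The limit in the central limit theorem of del Barrio and Loubes [9] degenerates when $\mu=\nu$. Finding the null law is posed in [10, Section 7, Problem 3]. Following work of Ledoux on smoothed samples, Feng and Mordant [11] ($d=2,3,4$) and Feng [12] ($d\ge5$) found it for one uniform sample on the flat torus. For two samples, Xu [13] determined the expected value up to $o(1/n)$ when $d=2$. I know of no previous two-sample null law for $d\ge2$.

### 1.2 Setting

Let $\Omega,\Omega'\subset\mathbb R^d$ be closures of bounded connected open sets with smooth boundary. Smooth means $C^\infty$ up to the boundary. Let $\mu=\rho\,dx$ with $\rho>0$ smooth on $\Omega$, and let $c$ be smooth on $\Omega\times\Omega'$.

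**Assumption.** There are a smooth diffeomorphism $T:\Omega\to\Omega'$ with $T_\#\mu=\nu$, smooth functions $\varphi_0,\psi_0$, and $\theta>0$, such that $D(x,y):=c(x,Ty)-\varphi_0(x)-\psi_0(Ty)$ satisfies
$$D(x,x)=0,\qquad D(x,y)\ge\theta|x-y|^2\qquad(x,y\in\Omega).\tag{2}$$

Then $\pi=(\mathrm{id},T)_\#\mu$ is the unique optimal plan. For $c=|x-y|^2$, the assumption holds for any two smooth positive densities on smooth uniformly convex domains, by the regularity theory of Caffarelli and Urbas [14]. For this cost it also holds on any $\Omega$ when $\mu=\nu$.

Put $g(x)=\nabla_y^2D(x,x)$, a positive definite matrix. For $f\in C^3(\Omega\times\Omega')$ let $\tilde f(x,y)=f(x,Ty)$. Let $b_f$ be the solution, with $\mu(b_f)=0$, of the Neumann problem
$$\operatorname{div}(\rho v_f)=0,\qquad v_f\text{ tangent to }\partial\Omega,\qquad v_f(x):=g(x)^{-1}\big(\nabla b_f(x)-\nabla_y\tilde f(x,x)\big).$$
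Set $a_f(x)=\tilde f(x,x)-b_f(x)$, and define $q_f$ by
$$\tilde f(x,y)=a_f(x)+b_f(y)+v_f(x)\cdot\nabla_xD(x,y)+q_f(x,y).\tag{3}$$
Finally, let $H_f(x)=\nabla_y^2q_f(x,x)$ and
$$L(f)=(\hat\mu-\mu)(a_f)+(\hat\nu-\nu)(b_f\circ T^{-1}).$$

### 1.3 Results

Throughout, $\|\cdot\|$ is the $L^2(\mathbb P)$ norm. The constants $C,\theta,\delta>0$ depend only on the population problem and may change from line to line.

**Theorem 1 (linearization).** Let $d,n,m$ be arbitrary, and let the weights be deterministic and at most $1/N$, where $N\ge1$. Then
$$\|\hat\pi(f)-\pi(f)-L(f)\|\le C\|f\|_{C^3}\big(\varepsilon_N+(\varepsilon_N/N)^{1/3}\big).$$

For $d=3$ the bound is of order $N^{-5/9}$.

Embed $\Omega\times\Omega'$ in a large flat torus of dimension $2d$, and let $\mathcal H$ be the Sobolev space $H^{-(d+4)}$ of that torus. If $n/m\to\tau\in[0,\infty)$, let $\mathbb G$ be the centred Gaussian element of $\mathcal H$ with
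$$\operatorname{Var}\mathbb G(f)=\operatorname{Var}_\mu(a_f)+\tau\operatorname{Var}_\mu(b_f).$$
For $d\ge3$, Goldman and Trevisan [15] proved that $\kappa_d=\lim n^{2/d}\,\mathbb E W_2^2(\hat\mu,\hat\nu)$ exists in $(0,\infty)$ for two uniform $n$-samples on the unit cube. Define
$$\mathbb B(f)=\frac{\kappa_d}{2d}\int_\Omega\operatorname{tr}(g^{-1}H_f)\,(\det g)^{1/d}\rho^{1-2/d}\,dx .$$
Taking $\tilde f=D$ shows that $\mathbb B\neq0$.

**Theorem 2 (limit law of the solution).** The following limits hold in $\mathcal H$ as $n\to\infty$.

- **(a)** If $d\le3$ and $n/m\to\tau\in[0,\infty)$, then $\sqrt n(\hat\pi-\pi)\Rightarrow\mathbb G$.
- **(b)** If $d=4$ and $m=n$, then $\sqrt n(\hat\pi-\pi)\Rightarrow\mathbb G+\mathbb B$.
- **(c)** If $d\ge5$ and $m=n$, then $n^{2/d}(\hat\pi-\pi)\to\mathbb B$ in probability.

In case (a), let $\hat\pi^*$ solve (1) after both samples are resampled with replacement. The conditional law of $\sqrt n(\hat\pi^*-\hat\pi)$ converges in probability to the law of $\mathbb G$. If $p\in(0,1)$ and $\hat t$ is the conditional $p$-quantile of $\|\hat\pi^*-\hat\pi\|_{\mathcal H}$, then
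$$\mathbb P\big(\|\hat\pi-\pi\|_{\mathcal H}\le\hat t\,\big)\to p.$$

Thus one gets a confidence set for the whole plan by solving (1) again with resampled right-hand sides. No tuning parameter is needed. For programs of fixed size, in contrast, limits are generally non-Gaussian and the ordinary bootstrap can fail.

Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of
$$Au=-\rho^{-1}\operatorname{div}(\rho g^{-1}\nabla u),\qquad g^{-1}\nabla u\text{ tangent to }\partial\Omega,$$
with $L^2(\mu)$-orthonormal eigenfunctions $e_k$. Let $\zeta_k$ be independent standard normal variables.

**Theorem 3 (second-order law of the value).** Let $d\in\{2,3\}$, $m=n$, and $V=\mathrm{OT}-\hat\mu(\varphi_0)-\hat\nu(\psi_0)$. Then
$$n(V-\mathbb EV)\Rightarrow\sum_{k\ge1}\frac{\zeta_k^2-1}{\lambda_k},\qquad n^2\operatorname{Var}V\to2\sum_{k\ge1}\lambda_k^{-2}.$$
In particular, when $\mu=\nu$ this holds for $V=W_2^2(\hat\mu,\hat\nu)$, with $g=2I$.

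I do not determine the law of $V-\mathbb EV$ for $d\ge4$, or the lower-order random part of $\hat\pi$ for $d\ge5$.

The main obstacle is the third term of (3). In the one-sample problem it vanishes after integration by parts against $\mu$. With two samples it does not, and its obvious bound $\sqrt{\varepsilon_n}$ is too large. We control it by moving one sample along the flow of $v_f$. The optimal value then becomes a stationary semiconcave process, and the term in question is its derivative.

## 2. Preliminaries

Replace $Y_j$ by $T^{-1}Y_j$, $f$ by $\tilde f$, and $c$ by $D$. This does not change the optimal matrices $P$. From now on both samples have law $\mu$, and the optimal value is $V=\hat\pi(D)$.

We extend functions beyond $\Omega$ with comparable norms, so Taylor's formula applies along segments. By (2), $\nabla D$ vanishes on the diagonal. Differentiating this identity gives
$$D=\tfrac12(x-y)^\top g(x)(x-y)+O(|x-y|^3),\qquad \nabla_xD=g(x)(x-y)+O(|x-y|^2).\tag{4}$$
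Hence $D\asymp|x-y|^2$ and $|\nabla_xD|^2\le CD$. Exchanging $x$ and $y$ leaves $g$ unchanged. Weyl's law and elliptic regularity give $\lambda_k\asymp k^{2/d}$ and $\|e_k\|_{C^3}\le Ck^C$.

This section and Section 4 also apply to the *model case*: the unit cube with $\rho=1$ and $D=|x-y|^2/2$. There the $e_k$ are products of cosines.

**Lemma 4.** Let $z_i\in\Omega$ be independent, and let $\hat\gamma=\sum\alpha_i\delta_{z_i}$ be a probability measure with deterministic weights $\alpha_i\le1/N$. If $\gamma=\mathbb E\hat\gamma\ge\theta\,dx$, then $\mathbb EW_2^2(\hat\gamma,\gamma)\le C_\theta\varepsilon_N$.

*Proof.* This is a standard argument. The Benamou–Brenier formula along the linear interpolation gives, as in [16],
$$W_2(\gamma_0,\gamma_1)\le C_\theta\|\gamma_0-\gamma_1\|_{(H^1)^*}\quad\text{if }\gamma_0\ge\theta\,dx.\tag{5}$$
Let $r=N^{-1/d}$. The Voronoi cells of a maximal $r$-separated subset of $\Omega$ have diameter at most $2r$ and volume at least $r^d/C$. Let $\Pi$ denote averaging over cells. It moves mass by at most $2r$, and independence gives
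$$\mathbb E\|\Pi\hat\gamma-\Pi\gamma\|^2_{(H^1)^*}\le N^{-1}\sup_z\|\Pi\delta_z\|_{(H^1)^*}^2\le CN^{-1}S_p^2\,r^{-2d/p},$$
where $S_p$ is the norm of the embedding $H^1\subset L^p$. Take $p=\infty$ if $d=1$ and $p=2d/(d-2)$ if $d\ge3$. If $d=2$, take $p=2+\log N$ and use $S_p\le C\sqrt p$. Now apply (5). ∎

As a function of the sample points, $V$ is a minimum of finitely many smooth functions. It is therefore Lipschitz. At its points of differentiability, every optimal $P$ satisfies
$$\nabla_iV=\sum_jP_{ij}\nabla_xD(X_i,Y_j),\tag{6}$$
where $\nabla_i$ is the gradient in $X_i$. Let $\mathbb E_i$ integrate over $X_i$ alone, and put
$$\mathcal I=\sum_{i\le n}\|V-\mathbb E_iV\|^2,\qquad \mathcal E=\sum_{i\le n}\mathbb E|\nabla_iV|^2 .$$
By (6) and Cauchy–Schwarz, $\sum_i|\nabla_iV|^2\le CV/N$. The same bound holds for the gradients in the $Y_j$. Lemma 4 gives $\mathbb EV\le C\varepsilon_N$. The Poincaré and Efron–Stein inequalities then give
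$$\mathcal I\le C\mathcal E\le C\varepsilon_N/N,\qquad \operatorname{Var}V\le C\varepsilon_N/N,\qquad\|V\|\le C\varepsilon_N.\tag{7}$$

## 3. Proof of Theorems 1 and 2(a)

**Lemma 5.** Let $v$ be a $C^1$ vector field, tangent to $\partial\Omega$, with $\operatorname{div}(\rho v)=0$. Then
$$\big\|\hat\pi\big(v(x)\cdot\nabla_xD\big)\big\|\le C\|v\|_{C^1}(\mathcal I\mathcal E)^{1/6}.$$

*Proof.* Assume $\|v\|_{C^1}\le1$. By (6), the random variable to be bounded is almost surely
$$Z=\sum_iG_i,\qquad G_i=v(X_i)\cdot\nabla_iV.$$
The flow $\Phi_t$ of $v$ preserves $\Omega$ and $\mu$. Let $V_t$ and $G_{i,t}$ denote $V$ and $G_i$ evaluated at $(\Phi_tX_1,\dots,\Phi_tX_n;Y)$. Then $V_t$ has the law of $V$. By Fubini's theorem, almost surely
$$V_t-V=\int_0^t\sum_iG_{i,s}\,ds.$$

The divergence theorem gives $\mathbb E_iG_i=0$. Since the flow acts on each point separately and preserves $\mu$, we also have $\mathbb E_iG_{i,s}=0$ and $\|G_{i,s}\|=\|G_i\|$. Therefore
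$$\|V_t-V\|^2=-2\,\mathbb E[V(V_t-V)]=-2\int_0^t\sum_i\mathbb E\big[(V-\mathbb E_iV)\,G_{i,s}\big]ds\le2|t|\sqrt{\mathcal I\mathcal E}.$$

The matrix $P$ is still feasible after the points have moved. Taylor's formula thus gives $V_{\pm t}\le V\pm tZ+Ct^2$. For $t>0$ it follows that
$$|Z|\le Ct+t^{-1}\big(|V_t-V|+|V_{-t}-V|\big).$$
Hence $\|Z\|\le Ct+Ct^{-1/2}(\mathcal I\mathcal E)^{1/4}$. Optimize over $t$. ∎

**Proof of Theorem 1.** Schauder estimates give
$$\|b_f\|_{C^{2,1/2}}+\|v_f\|_{C^1}\le C\|f\|_{C^3}.$$
We have $q_f(x,x)=0$. By (4), also
$$\nabla_yq_f(x,x)=\nabla_yf(x,x)-\nabla b_f(x)+g(x)v_f(x)=0.$$
Thus $|q_f|\le C\|f\|_{C^3}D$. Since $\pi(f)=\mu(a_f+b_f)$, integrating (3) gives
$$\mathcal R(f):=\hat\pi(f)-\pi(f)-L(f)=\hat\pi(v_f\cdot\nabla_xD)+\hat\pi(q_f).\tag{8}$$
Apply Lemma 5 and (7). ∎

**Proof of Theorem 2(a) and the bootstrap claim.** The trigonometric orthonormal basis $(f_j)$ of $H^{d+4}$ satisfies
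$$\sum_j\|f_j\|_{C^3}^2<\infty,\qquad\|\gamma\|_{\mathcal H}^2=\sum_j\gamma(f_j)^2.\tag{9}$$
So Theorem 1 gives $\mathbb E\|\mathcal R\|^2_{\mathcal H}=o(1/n)$ when $d\le3$. By (9), $L$ is the sum of two independent centred averages of bounded i.i.d. elements of $\mathcal H$. The central limit theorem in Hilbert space proves (a).

Resampling replaces the weights by multinomial weights that are independent of the data. With probability tending to one, these are all at most $C\log n/n$. Applying Theorem 1 conditionally on the weights gives
$$\hat\pi^*-\hat\pi=L^*-L+o_P(n^{-1/2})\quad\text{in }\mathcal H,$$
where $L^*$ is the linear term for the new weights. The bootstrap central limit theorem for Hilbert-valued means [17] applies to $L^*-L$.

Finally, $\mathbb G\ne0$, as one sees by taking $f=f(x)$. So the distribution function of $\|\mathbb G\|_{\mathcal H}$ is continuous and strictly increasing on $[0,\infty)$. The coverage statement follows. ∎

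## 4. A small dual solution

From now on $m=n$, the weights are uniform, and $d\ge2$. Put $\ell=n^{-1/d}$ and $\bar\ell=\ell\log n$. Let $\mathcal G$ be the event that both $W_\infty(\hat\mu,\mu)$ and $W_\infty(\hat\nu,\mu)$ are at most $\bar\ell$.

García Trillos and Slepčev [18, Theorem 1.1] treat densities bounded above and below on bounded connected Lipschitz domains. Their theorem gives $\mathbb P(\mathcal G^c)=O(n^{-p})$ for every $p$. We may therefore ignore $\mathcal G^c$ in expectations of polynomially bounded variables. On $\mathcal G$, Birkhoff's theorem provides a permutation $\sigma'$ with
$$|X_i-Y_{\sigma'(i)}|\le2\bar\ell\quad\text{for all }i.\tag{10}$$

**Lemma 6.** There are random numbers $\psi_j$ with the following properties. The function $\phi(x)=\min_j\{D(x,Y_j)-\psi_j\}$ has $\mu(\phi)=0$, the pair $(\phi(X_i),\psi_j)$ is an optimal dual solution, and:

1. $\mathbb E\mu(|\nabla\phi|^2)\le C\varepsilon_n$ and $\mathbb E\mu(\phi^2)=n\mathcal I$.
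2. If $d\ge3$, then $\mathbb E\mu(\phi^2)+\mathbb E\hat\mu(\phi^2)\le C\ell^2n^{-\delta}$.
3. $\mathbb E\hat\pi(|x-y|^4)$ is at most $C\ell^3n^{-\delta}$ if $d\ge3$, and at most $C\bar\ell^3$ if $d=2$.

*Proof.* **Construction and part 1.** We use the marginal-cost prices of Leonard [19], which also appear in [13]. Put
$$\phi(x)=n\{V(x,X_2,\dots,X_n;Y)-\mathbb E_1V\}.$$
Let $C_j$ be the least total cost of matching $X_2,\dots,X_n$ with the points $Y_l$, $l\ne j$. Then $\phi$ has the stated form with $\psi_j=n\mathbb E_1V-C_j$.

To check dual optimality, relabel the $Y_j$ so that the identity matching is optimal. Take any optimal dual solution $(p_i,p_j')$. Give the arc $i\to j$ the length
$$\bar D_{ij}=D(X_i,Y_j)-p_i-p'_j\ge0,\qquad\text{so that }\bar D_{ii}=0.$$
A matching that competes for $C_j$ consists of a path from $j$ to $1$ and disjoint cycles. Hence $C_j=\text{const}-p_j'+\operatorname{dist}(j,1)$, and
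$$D(X_i,Y_j)+C_j=\text{const}+p_i+\bar D_{ij}+\operatorname{dist}(j,1).$$
By the triangle inequality this is smallest at $j=i$. That is complementary slackness.

The function $\phi$ does not depend on $X_1$. Exchangeability gives $\mathbb E\mu(|\nabla\phi|^2)=n\mathcal E$ and $\mathbb E\mu(\phi^2)=n\mathcal I$. Part 1 follows from (7).

**Passing from $\mu$ to $\hat\mu$.** Let $\sigma$ be an optimal permutation. At each point, $\phi$ is touched from above by one of the functions $D(\cdot,Y_j)-\psi_j$, and these have bounded Hessians. Use this at a differentiability point $x$, and at $X_i$ with $j=\sigma(i)$. If $|x-X_i|\le\bar\ell$, we get
$$|\phi(X_i)-\phi(x)|\le C\bar\ell\,\big(|\nabla\phi(x)|+|X_i-Y_{\sigma(i)}|+\bar\ell\big).$$
Square this and integrate against a $W_\infty$-optimal coupling of $\hat\mu$ and $\mu$. This yields
$$\|\hat\mu(\phi)\|\le C\bar\ell^2,\qquad\mathbb E\hat\mu(\phi^2)\le2\,\mathbb E\mu(\phi^2)+C\bar\ell^4.\tag{11}$$

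**Part 2.** Fix $k\ge1$. Let $u=\pm\theta e_k/\|e_k\|_{C^3}$, with $\theta$ so small that $h=Au$ satisfies $|h|\le1/2$. Put $\xi=g^{-1}\nabla u$. The constants below do not depend on $k$. For $s\in(0,1)$ we generate a sample from $(1+sh)\mu$ in two ways.

First, replace each $X_i$, independently with probability $s$, by a fresh point with law $(1+h)\mu$. Let $V'$ be the new optimal value. The pair $(\phi,\psi)$ is still dual feasible, so
$$\mathbb E[V'\mid X,Y]\ge V+s\{\mu(h\phi)-\hat\mu(\phi)\}.\tag{12}$$

Second, let $\Psi_s$ be the flow of the time-dependent field $\xi/(1+sh)$, which is tangent to the boundary. By the continuity equation, $\Psi_s$ maps $\mu$ to $(1+sh)\mu$. Also $\Psi_s(x)=x+s\xi(x)+O(s^2)$. By (4),
$$\xi(x)\cdot\nabla_xD(x,y)=u(x)-u(y)+O(|x-y|^2).$$
Keeping the old matching therefore gives
$$V'\overset{\rm law}{=}V(\Psi_sX;Y)\le V+s(\hat\mu-\hat\nu)(u)+CsV+Cs^2.\tag{13}$$

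By (7), $\|V-\mathbb EV\|\le C\ell n^{-1/2}$. So (13) implies
$$\|(V'-\mathbb EV)_+\|\le C\big(\ell n^{-1/2}+sn^{-1/2}+s\ell^2+s^2\big).$$
Combining this with (11), (12) and Jensen's inequality gives
$$\|\mu(h\phi)_+\|\le C\big(\bar\ell^2+n^{-1/2}+s+\ell n^{-1/2}/s\big).$$
Choose $s=\ell^{1/2}n^{-1/4}$, which is at most $\ell n^{-1/12}$ for $d\ge3$. Using both signs of $u$, we obtain $\|\mu(e_k\phi)\|\le Ck^C\ell n^{-\delta}$. With part 1, for every $K\ge1$,
$$\mathbb E\mu(\phi^2)\le CK^C\ell^2n^{-2\delta}+C\ell^2/\lambda_K.$$
Take $K$ to be a small power of $n$, and use (11).

**Part 3.** Let $\Theta(t)=t|t|$. It is increasing, and $\Theta(t)-\Theta(t-r)\ge r^2/2$ for $r\ge0$. Write $\phi_i=\phi(X_i)$. We have $-\psi_{\sigma(i)}=\phi_i-D(X_i,Y_{\sigma(i)})$. On $\mathcal G$, dual feasibility and (10) give $-\psi_{\sigma'(i)}\ge\phi_i-C\bar\ell^2$. Hence
$$\frac12\sum_iD(X_i,Y_{\sigma(i)})^2\le\sum_i\Theta(\phi_i)-\sum_j\Theta(-\psi_j)\le C\bar\ell^2\sum_i(|\phi_i|+\bar\ell^2).$$
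Every optimal plan is a mixture of optimal permutations. Now use part 2 if $d\ge3$. If $d=2$, use $\mathbb E\hat\mu(\phi^2)\le C\bar\ell^2$, which follows from part 1, (7) and (11). ∎

## 5. Proof of Theorem 2(b) and (c)

**Proposition 7.** For $d\ge3$ and every smooth $D$ satisfying (2),
$$n^{2/d}V\to J(g):=\frac{\kappa_d}2\int_\Omega(\det g)^{1/d}\rho^{1-2/d}\,dx\quad\text{in probability}.$$

For squared Euclidean cost and $d\ge5$ this is contained in Xu's resolution of a conjecture of Barthe and Bordenave [13]; see also Huesmann and Wachtel [20]. We need a variable $g$, so we give a proof based on Lemma 6.

*Proof.* In the model case the claim follows from [15] and the variance bound in (7). For the general case fix a small $\eta>0$. Constants $C,\theta$ and terms $O(\eta)$ are uniform in $\eta$. All other asymptotic notation refers to $n\to\infty$ with $\eta$ fixed.

**Blocks.** By Vitali's covering theorem there are finitely many disjoint cells
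$$Q_k=x_k+r_k\,g(x_k)^{-1/2}[-\tfrac12,\tfrac12]^d\subset\Omega,\qquad r_k\le\eta,$$
whose union $Q$ has $\mu(Q)\ge1-\eta$. On $Q_k\times Q_k$ we have $D=(1+O(\eta))D_k$, where $D_k=\frac12(x-y)^\top g(x_k)(x-y)$. Write
$$\mu=\mu_0+\sum_kp_k\operatorname{Unif}(Q_k),\qquad p_k=(1-\eta)|Q_k|\min_{Q_k}\rho.$$
Generate each sample point by first drawing its component in this mixture. Condition on these labels. With probability tending to one, all label counts are within $\sqrt n\log n$ of their means, and we assume this.

*Block $k$* consists of the first $n_k=\lfloor(1-\eta)np_k\rfloor$ points with label $k$ from each sample. The remaining points are *leftovers*. Each sample has the same number $N\asymp\eta n$ of leftovers. The intensities of the two sets of leftovers are at least $\theta\eta n$ on $\Omega$ and at most $C\eta n$ on $Q$. They differ uniformly by $O(\sqrt n\log n)$.

Each block, with cost $D_k$, is a rescaled model case. Let $S$ be the sum of the optimal total costs of the blocks. Since $r_k^2=|Q_k|^{2/d}\det g(x_k)^{1/d}$,
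$$S=(1+o_P(1))\frac{\kappa_d}2\sum_kr_k^2n_k^{1-2/d}=\big(J(g)+O(\eta)+o_P(1)\big)n\ell^2.\tag{14}$$

**Upper bound.** Match each block internally, and match the leftovers to each other. By Lemma 4 and (5), the leftovers have expected total cost at most $CN^{1-2/d}+o(n\ell^2)$. So for large $n$,
$$nV\le(1+C\eta)S+\Xi_1,\qquad \Xi_1\ge0,\quad\mathbb E\,\Xi_1\le C\eta^{1/3}n\ell^2.\tag{15}$$

**Lower bound.** Apply Lemma 6 to each block and rescale. This defines $\phi$ on $Q$, and $\psi_j$ at block points. Since $n_k\ge\theta nr_k^d$, we have $\mathbb E\int_Q|\nabla\phi|^2\le C\ell^2$. For a leftover $Y_j\in Q$, put
$$\psi_j=-\phi(Y_j)-C\eta^{-1/2}|\nabla\phi(Y_j)|^2 .$$
Set $\phi$ and $\psi_j$ equal to zero outside $Q$.

For $x\in Q_k$ and almost every $y\in Q_k$, we have $\phi(x)\le\phi(y)+\nabla\phi(y)\cdot(x-y)+D_k(x,y)$. By Young's inequality, for block points and leftovers alike,
$$\phi(x)+\psi_j\le(1+\sqrt\eta)D_k(x,Y_j)\qquad(x,Y_j\in Q_k).$$
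The leftovers are independent of $\phi$. Parts 2 and 3 of Lemma 6, with complementary slackness in the blocks, therefore give
$$\sum_i\phi(X_i)^2+\sum_j(\psi_j)_+^2=O_P(n^{1-\delta}\ell^2).\tag{16}$$

Let $M=(\log n)^3$ and $\chi(x)=\min\{1,M\operatorname{dist}(x,\mathbb R^d\setminus Q)\}$. If $x$ and $y$ do not lie in a common cell, then $\chi(x),\chi(y)\le M|x-y|$. If they do, we use $|\chi(x)-\chi(y)|\le M|x-y|$. In both cases,
$$\chi(X_i)\phi(X_i)+\chi(Y_j)\psi_j\le(1+C\sqrt\eta)D(X_i,Y_j)+M|X_i-Y_j|\big(|\phi(X_i)|+(\psi_j)_+\big).$$
Sum this along an optimal matching of the full samples. By Cauchy–Schwarz, (16) and $V=O_P(\ell^2)$,
$$\Sigma:=\sum_i\chi(X_i)\phi(X_i)+\sum_j\chi(Y_j)\psi_j\le(1+C\sqrt\eta)\,nV+o_P(n\ell^2).\tag{17}$$

It remains to bound $\Sigma$ from below. The block points contribute
$$S-\sum_i(1-\chi(X_i))\phi(X_i)-\sum_j(1-\chi(Y_j))\psi_j,$$
with sums over block points. Pair the points of each block as in (10), and use dual feasibility. The two subtracted sums together are then at most
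$$O_P(\bar\ell^2)\,\#\{j:\chi(Y_j)<1\}+O_P(M\bar\ell)\sum_i|\phi(X_i)|.$$
This is $o_P(n\ell^2)$, by (16) and because only $O_P(n/M)$ block points have $\chi<1$.

The leftovers contribute at least
$$\sum_i(\chi\phi)(X_i)-\sum_j(\chi\phi)(Y_j)-\Xi_2,\qquad\Xi_2=C\eta^{-1/2}\sum_j|\nabla\phi(Y_j)|^2,$$
with sums over leftovers in $Q$. Given the blocks, the difference of the first two sums has mean and standard deviation $O(\sqrt n\log n)\|\phi\|_{L^2(Q)}$. This is $o_P(n\ell^2)$, because $d\ge3$. The intensity bound gives $\mathbb E\,\Xi_2\le C\sqrt\eta\,n\ell^2$.

Thus $\Sigma\ge S-\Xi_2-o_P(n\ell^2)$. Combine this with (14), (15) and (17). Apply Markov's inequality to $\Xi_1$ and $\Xi_2$, and let $\eta\to0$. ∎

**Proof of Theorem 2(b) and (c).** Let $d\ge4$ and let $f$ be smooth. Lemma 6 gives $\mathcal I\le C\ell^2n^{-1-\delta}$. Since $(\ell^2/n)^{1/3}\le\ell^2$, Lemma 5 yields
$$\|\hat\pi(v_f\cdot\nabla_xD)\|=o(\ell^2).$$

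For small $|s|$, the cost $D+sq_f$ is smooth and satisfies (2), with matrix $g+sH_f$. Let $V^{(s)}$ be its optimal value. Since $V^{(s)}\le V+s\hat\pi(q_f)$, for small $s>0$ we have
$$\frac{V^{(s)}-V}{s}\le\hat\pi(q_f)\le\frac{V-V^{(-s)}}s.$$
Apply Proposition 7 and then let $s\to0$. This gives, in probability,
$$\ell^{-2}\hat\pi(q_f)\to\frac{d}{ds}J(g+sH_f)\Big|_{s=0}=\mathbb B(f).$$

By (8), $\ell^{-2}\mathcal R(f)\to\mathbb B(f)$ in probability. Both $\|\ell^{-2}\mathcal R(f)\|$ and $|\mathbb B(f)|$ are at most $C\|f\|_{C^3}$. By (9), it follows that $\ell^{-2}\mathcal R\to\mathbb B$ in probability in $\mathcal H$. Finally, $\sqrt nL\Rightarrow\mathbb G$ in every dimension, while $\sqrt n\,\ell^2$ equals $1$ for $d=4$ and diverges for $d\ge5$. ∎

## 6. Proof of Theorem 3

As in Feng and Mordant [11], we compare $V$ with a Green-kernel $U$-statistic and cut off high frequencies. Their analytic input is the one-sample torus theory of [5]. Here that role is played by Lemma 6(3), which for $d=2,3$ gives
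$$\mathbb E\hat\pi(|x-y|^4)\le Cn^{-1-\delta}.\tag{18}$$

Put $\Lambda=n^{2/5}$ and $\mathcal K=\{k\ge1:\lambda_k\le\Lambda\}$. Let $\mathcal V$ be the span of the $e_k$ with $k\in\mathcal K$. Define
$$r_u(x,y)=g(x)^{-1}\nabla u(x)\cdot\nabla_xD(x,y)-u(x)+u(y).$$

**Lemma 8.** For $d=2,3$,
$$\sup_x\sum_{k\in\mathcal K}\frac{|\nabla e_k(x)|^2}{\lambda_k}\le C\Lambda^{d/2},\qquad\sum_{k\in\mathcal K}\frac{\|\hat\pi(r_{e_k})\|^2}{\lambda_k^2}\le Cn^{-1-\delta}.$$

*Proof.* Elliptic regularity gives $\|u\|_{H^j}\le C\|A^{j/2}u\|_{L^2(\mu)}$ for $u\in\mathcal V$ and $j\le4$. By the Gagliardo–Nirenberg inequality,
$$\|\nabla u\|_\infty\le C\|u\|_{H^1}^{1-d/4}\|u\|_{H^3}^{d/4}\le C\Lambda^{d/4}\|A^{1/2}u\|_{L^2(\mu)}.$$
The first bound follows by duality.

For the second, note that $\sum_{k\in\mathcal K}\lambda_k^{-2}\hat\pi(r_{e_k})^2$ is the supremum of $\hat\pi(r_u)^2$ over $u\in\mathcal V$ with $\|Au\|_{L^2(\mu)}\le1$. Fix such a $u$ and put $\varrho=\Lambda^{-1/2}$. Extend $u$ to $\mathbb R^d$ so that $\|u\|_{H^{2+j}}\le C\varrho^{-j}$ for $j=0,1,2$.

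Let $F=|\nabla u|+|\nabla^2u|$ and $F^*(x)=\sup_{B(x,\varrho)}F$. For $d\le3$ the scaled Sobolev inequality reads
$$\sup_{B(x,\varrho)}|w|^2\le C\sum_{j\le2}\varrho^{2j-d}\int_{B(x,\varrho)}|\nabla^jw|^2.$$
Applying it to $\nabla u$ and $\nabla^2u$ and integrating in $x$ gives $\|F^*\|_{L^2}\le C$.

Let $\mathcal M$ be the centred Hardy–Littlewood maximal operator. The pointwise inequality of Bojarski and Hajłasz [21] states that
$$|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\le C|x-y|^2\big(\mathcal M|\nabla^2u|(x)+\mathcal M|\nabla^2u|(y)\big).$$
With (4), it gives $|r_u(x,y)|\le C|x-y|^2(\mathcal MF(x)+\mathcal MF(y))$.

If $|x-x'|<\varrho$, then $\mathcal MF(x)\le\mathcal MF^*(x')$. Averaging over $x'$ and using the $L^2$ maximal inequality gives
$$\hat\mu\big((\mathcal MF)^2\big)\le C\varrho^{-d}\sup_z\hat\mu(B(z,\varrho)).$$
This is at most $C$ on $\mathcal G$, since $\bar\ell\le\varrho$ for large $n$. It is always at most $Cn$. The same bounds hold for $\hat\nu$. By Cauchy–Schwarz, $\hat\pi(r_u)^2\le C\hat\pi(|x-y|^4)$ on $\mathcal G$, uniformly in $u$. Now use (18). ∎

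Write $X_{n+j}=Y_j$. Let $\varsigma_i=1$ for $i\le n$ and $\varsigma_i=-1$ for $i>n$. Define
$$U=\frac1{n^2}\sum_{i<j\le2n}\varsigma_i\varsigma_j\sum_{k\ge1}\frac{e_k(X_i)e_k(X_j)}{\lambda_k},\qquad R=V-\mathbb EV-U.$$
The series converges in $L^2$ because $\sum\lambda_k^{-2}<\infty$. With $\Delta_k=(\hat\mu-\hat\nu)(e_k)$,
$$nU=\sum_{k\ge1}\frac{n\Delta_k^2-(\hat\mu+\hat\nu)(e_k^2)}{2\lambda_k}.$$
These terms are orthogonal, with variances $(2-1/n)\lambda_k^{-2}$. Truncation and the multivariate central limit theorem show that $nU$ has the limit law and limiting variance stated in Theorem 3. It remains to prove
$$\|R\|^2\le Cn^{-2-\delta}.\tag{19}$$

For a multi-index $\mathbf k=(k_1,\dots,k_{2n})$, write $\hat R(\mathbf k)=\mathbb E[R\prod_ie_{k_i}(X_i)]$ and $\lambda(\mathbf k)=\sum_i\lambda_{k_i}$. Note that $\hat R(\mathbf 0)=0$.

**High frequencies.** The gradient bound in (7), for both samples, gives $\sum_{\mathbf k}\lambda(\mathbf k)\hat V(\mathbf k)^2\le C\varepsilon_n/n$. Hence
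$$\sum_{\lambda(\mathbf k)>\Lambda}\hat R(\mathbf k)^2\le\frac{C\varepsilon_n}{n\Lambda}+\frac{C}{n^2}\sum_{2\lambda_k>\Lambda}\lambda_k^{-2}\le Cn^{-2-1/15}.$$

**Low frequencies.** For $0<\lambda(\mathbf k)\le\Lambda$, insert the identity $1=\sum_{i\le2n}\lambda_{k_i}/\lambda(\mathbf k)$ into $\sum\hat R(\mathbf k)^2$. The two samples are treated in the same way, so it suffices to bound
$$\mathcal S=\sum_{0<\lambda(\mathbf k)\le\Lambda}\ \sum_{i\le n}\frac{\lambda_{k_i}}{\lambda(\mathbf k)}\hat R(\mathbf k)^2.$$
In a nonzero term, put $k=k_i$, and let $\mathbf m$ be $\mathbf k$ with its $i$th entry set to zero. Let $z(\mathbf m)$ be the number of zeros among the first $n$ entries of $\mathbf m$. For large $n$,
$$z(\mathbf m)\ge n-\Lambda/\lambda_1\ge n/2.$$
Each pair $(k,\mathbf m)$ arises from $z(\mathbf m)$ choices of $i$. Since $R$ is symmetric in $X_1,\dots,X_n$, all these choices give the same $\hat R(\mathbf k)$.

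Define $B_kR=\sum_{i\le n}\mathbb E_i[e_k(X_i)R]$. Then $\widehat{B_kR}(\mathbf m)=z(\mathbf m)\hat R(\mathbf k)$, and so
$$\mathcal S\le\frac2n\sum_{k\in\mathcal K}\sum_{\mathbf m}\frac{\lambda_k}{\lambda_k+\lambda(\mathbf m)}\widehat{B_kR}(\mathbf m)^2.\tag{20}$$

We now compute $B_kR$. Put $G_{k,i}=g(X_i)^{-1}\nabla e_k(X_i)\cdot\nabla_iV$. Integration by parts, formula (6), and the definition of $U$ give, in turn,
$$\lambda_kB_kV=\sum_{i\le n}\mathbb E_iG_{k,i},\qquad\sum_{i\le n}G_{k,i}=\Delta_k+\hat\pi(r_{e_k}),\qquad\lambda_kB_kU=\Delta_k-\frac{\hat\mu(e_k)}n.$$
The terms $\Delta_k$ cancel, leaving
$$\lambda_kB_kR=\hat\pi(r_{e_k})+\frac{\hat\mu(e_k)}n-\Gamma_k,\qquad\Gamma_k=\sum_{i\le n}(1-\mathbb E_i)G_{k,i}.$$

We have $\hat\Gamma_k(\mathbf m)=\sum_{i\le n:\,m_i\ne0}\hat G_{k,i}(\mathbf m)$. This sum has at most $\lambda(\mathbf m)/\lambda_1$ terms. Cauchy–Schwarz and Parseval's identity give
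$$\sum_{\mathbf m}\frac{\hat\Gamma_k(\mathbf m)^2}{\lambda_k+\lambda(\mathbf m)}\le\frac1{\lambda_1}\sum_{i\le n}\|G_{k,i}\|^2.$$
Substitute into (20) and apply Lemma 8:
$$\mathcal S\le\frac Cn\sum_{k\in\mathcal K}\Big(\frac{\|\hat\pi(r_{e_k})\|^2+n^{-3}}{\lambda_k^2}+\frac1{\lambda_k}\sum_{i\le n}\|G_{k,i}\|^2\Big)\le\frac Cn\big(n^{-1-\delta}+\Lambda^{d/2}\mathcal E\big).$$
For $d=2,3$, (7) gives $\Lambda^{d/2}\mathcal E\le Cn^{-1-1/15}$. This proves (19), and hence Theorem 3. ∎

## References

1. M. Klatt, A. Munk, Y. Zemel. Limit laws for empirical optimal solutions in random linear programs. *Ann. Oper. Res.* (2022).
2. S. Liu, F. Bunea, J. Niles-Weed. Asymptotic confidence sets for random linear programs. arXiv:2302.12364.
3. A. González-Sanz, J.-M. Loubes, J. Niles-Weed. Weak limits of entropy regularized optimal transport; potentials, plans and divergences. Preprint (2022).
4. T. Manole, S. Balakrishnan, J. Niles-Weed, L. Wasserman. Central limit theorems for smooth optimal transport maps. arXiv:2312.12407.
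5. M. Goldman, M. Huesmann. A fluctuation result for the displacement in the optimal matching problem. *Ann. Probab.* (2022).
6. A. González-Sanz, G. Mordant, S. Sheng. Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.
7. H. Kono. Central limit theorems for optimal transport functionals. arXiv:2610.27857.
8. T. Manole, S. Balakrishnan, J. Niles-Weed, L. Wasserman. Plugin estimation of smooth optimal transport maps. *Ann. Statist.* (2024).
9. E. del Barrio, J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. *Ann. Probab.* (2019).
10. E. del Barrio, A. González-Sanz, J.-M. Loubes, D. Rodríguez-Vítores. Distributional limit theory for optimal transport. arXiv:2505.19104.
11. S. Feng, G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
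12. S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
13. Y. Xu. Random matching between distinct distributions in two dimensions. arXiv:2610.40509.
14. L. Caffarelli. Boundary regularity of maps with convex potentials II. *Ann. of Math.* (1996). J. Urbas. On the second boundary value problem for equations of Monge–Ampère type. *J. Reine Angew. Math.* (1997).
15. M. Goldman, D. Trevisan. Convergence of asymptotic costs for random Euclidean matching problems. *Probab. Math. Phys.* (2021).
16. R. Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. *ESAIM: COCV* (2018).
17. E. Giné, J. Zinn. Bootstrapping general empirical measures. *Ann. Probab.* (1990).
18. N. García Trillos, D. Slepčev. On the rate of convergence of empirical measures in ∞-transportation distance. *Canad. J. Math.* (2015).
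19. H. Leonard. Elicitation of honest preferences for the assignment of individuals to positions. *J. Polit. Econ.* (1983).
20. M. Huesmann, A. Wachtel. Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.
21. B. Bojarski, P. Hajłasz. Pointwise inequalities for Sobolev functions and some applications. *Studia Math.* (1993).
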